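\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Stokes system in general planar domains]{Regularity of solutions to the Stokes system in general planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the velocity of a Stokes flow with the no-slip condition is bounded in every open subset of the plane, whatever the number and shape of the holes. The constant is absolute, and the estimate gives the planar form of the inequality conjectured by Xie. We also show that a boundary point is regular for the Stokes system exactly when it satisfies Wiener's condition, and that the $L^\infty$ resolvent estimate holds uniformly over all simply connected domains.
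\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Stokes system describes slow viscous flow past obstacles, and in porous media or suspensions the obstacles are numerous and irregular. Its $L^2$ theory needs no assumptions on the domain \cite{So}. Its pointwise theory has needed strong ones, since there is no maximum principle and the pressure is not controlled near a rough boundary.

{\it This paper removes all such assumptions in two dimensions: the velocity is always bounded, and its continuity at a boundary point is decided by logarithmic capacity.}

Let $\Omega\subset\RR^2$ be open and let $\mathcal V$ be the set of divergence-free fields in $C_0^\infty(\Omega)$. Denote by $V$ and $H$ its closures in $W^{1,2}(\RR^2)$ and $L^2(\RR^2)$. A solution of $-\Delta u+\nabla p=f$, $\operatorname{div}u=0$, $u|_{\partial\Omega}=0$ is a field $u\in V$ such that
\begin{equation}\label{weak}
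\int\nabla u:\nabla v\,dx=\int f\cdot v\,dx\qquad\text{for all }v\in V.
\end{equation}
The form on the left defines the Stokes operator $A$ in $H$.

For the Dirichlet Laplacian in any planar open set, the maximum principle gives $\|u\|_{\infty}^2\le C\|u\|_2\|\Delta u\|_2$. Xie \cite{X1} found the sharp three-dimensional inequality of this kind and conjectured its analogue for $A$ \cite{X2}. Heywood \cite{He} explained why a bound independent of the domain matters for the Navier--Stokes equations. Estimates for $A$ are known in Lipschitz domains \cite{BS,BPS,GT} and in $C^1$ domains (see, most recently, \cite{Li}), with constants that depend on the boundary.

The closest result for general domains is due to Mayboroda and Maz'ya \cite{MM}. Its case $m=n=2$ says that $\nabla\psi$ is bounded if $\Delta^2\psi\in C_0^\infty(\Omega)$ and $\psi\in\mathring W^{2,2}(\Omega)$. This covers the Stokes system when $\RR^2\setminus\Omega$ is connected. In general, however, the stream function takes a different unknown value on each component of the complement, and the test functions of \cite{MM} are not admissible. To our knowledge, even the boundedness of $u$ has been open. Our main result is the following.

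\begin{theorem}\label{t1}
Let $\Omega\subset\RR^2$ be any open set, $1<q\le2$, $f\in L^q(\Omega)$, and let $u\in V$ satisfy \eqref{weak}. Then for all $x\in\Omega$ and $r>0$
\begin{equation}\label{local}
|u(x)|\le C_q\Big(r^{-1}\|u\|_{L^2(B_r(x))}+\|\nabla u\|_{L^2(B_r(x))}+r^{2-2/q}\|f\|_{L^q(B_r(x))}\Big),
\end{equation}
where $C_q$ depends on $q$ only. In particular, with an absolute constant $C$,
\begin{equation}\label{xie}
\|u\|_{L^\infty(\Omega)}^2\le C\,\|u\|_{L^2(\Omega)}\|Au\|_{L^2(\Omega)}\qquad\text{for all }u\in D(A).
\end{equation}
\end{theorem}

We do not determine the best constant in \eqref{xie}, and we do not treat three dimensions.

Boundedness cannot be improved to continuity, and the obstruction can be described exactly. For bounded $\Omega$, call $O\in\partial\Omega$ {\it regular} if $u(x)\to0$ as $x\to O$ for every $f\in C_0^\infty(\Omega)$. Let $\gamma$ denote logarithmic capacity (transfinite diameter).

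\begin{theorem}\label{t2}
Let $\Omega\subset\RR^2$ be any bounded open set. A point $O\in\partial\Omega$ is regular for the Stokes system if and only if
\begin{equation}\label{wiener}
\int_0^1\frac{dr}{r\,\log\big(8r/\gamma(\overline{B_r(O)}\setminus\Omega)\big)}=\infty .
\end{equation}
\end{theorem}

Condition \eqref{wiener} is Wiener's condition in its relative-capacity form \cite{HKM}. Thus the Stokes system and the Laplacian have the same regular points. For scalar equations of order $2m$ in $\RR^{2m}$ the Wiener test is due to Maz'ya \cite{Ma}.

Our last theorem concerns the Stokes semigroup on bounded functions. Its analyticity was proved by Abe and Giga \cite{AG} for smooth bounded domains; see \cite{AGH} for the resolvent and \cite{AGSS} for certain unbounded planar domains. Geng and Shen \cite{GS} reached bounded and exterior Lipschitz domains in the plane.

\begin{theorem}\label{t3}
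Let $0<\theta<\pi$ and let $\Omega\subset\RR^2$ be any simply connected domain, bounded or not. Then
\begin{equation}\label{res}
|\lambda|\,\|(\lambda+A)^{-1}f\|_{L^\infty(\Omega)}\le C\|f\|_{L^\infty(\Omega)},\qquad f\in\mathcal V,\quad \lambda\ne0,\quad|\arg\lambda|\le\theta,
\end{equation}
where $C$ depends on $\theta$ only. If $\Omega$ is bounded and finitely connected, \eqref{res} holds with $C=C(\theta,\Omega)$.
\end{theorem}

The method comes from \cite{MM}, which builds on Maz'ya's weighted positivity \cite{Ma}. The equation is tested with the solution times a weight. In even dimensions the weight is logarithmic, and the resulting identity isolates the value of the solution on a small sphere. Here the weight must also be locally constant on the complement of $\Omega$. Our main technical result, Proposition~\ref{flat}, says that this can be arranged at a cost proportional to the capacity of the complement, for an arbitrary closed set. The solution itself vanishes on that set, so its own energy pays this cost. Corrections of this type were known for periodic holes \cite{Al}; see also \cite{Sv} for domains with a bounded number of holes. Our use of Whitney coverings is reminiscent of Hedberg's spectral synthesis \cite{Hed}.

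\section{Approximation by functions locally constant on the complement}\label{s2}

We first fix notation. Put $K=\RR^2\setminus\Omega$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Functions on $\Omega$ are extended by zero. We write $B_r=B_r(0)$, and $tB$ is the disc concentric with $B$ and $t$ times as large. Constants $C$ are absolute, except that they may depend on $q$ in Sections~\ref{s3} and~\ref{s4}, and as indicated in Section~\ref{s6}.

For a disc $B$ of radius $r$ let
\[
\tn{g}_B=r^{-1}\|g\|_{L^2(B)}+\|\nabla g\|_{L^2(B)}+r\|\nabla^2g\|_{L^2(B)}.
\]
By the Sobolev embedding, $\|g\|_{L^\infty(B)}\le C\tn g_B$ and $\tn{gh}_B\le C\tn g_B\tn h_B$. Composition with a fixed smooth function is Lipschitz on bounded sets of this norm. If $g$ has compact support in $B$, then $\tn g_B\le Cr\|\nabla^2g\|_2$.

Call $\Theta\in W^{2,2}_{loc}(\RR^2)$ {\it flat} if it is locally constant in a neighborhood of $K$. If $\Theta$ is flat and has compact support, then $\nabla^\perp\Theta\in V$, by mollification. Every $u\in V$ equals $\nabla^\perp\psi$, where $\psi$ is a limit in $W^{2,2}_{loc}$ of smooth flat functions. Consequently
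\begin{equation}\label{adm}
\nabla^\perp\big(\Theta\,(\psi-a)\big)\in V\quad\text{for every constant $a$ and every flat $\Theta$ with compact support.}
\end{equation}

Let $\Gamma(x)=\log(16/|x|)$, and let $\capa F=1/\log(16/\gamma(F))$ for compact $F\subset\overline B_3$. We use the following classical facts \cite[Chapters 3--5]{Ra}. Capacity is continuous along decreasing sequences of compact sets. A disc of radius $\rho$ has $\gamma=\rho$, and a segment of length $l$ has $\gamma=l/4$. If $\capa F>0$, then $F$ carries an equilibrium measure $\mu$ of total mass $\capa F$. It satisfies $\Gamma*\mu\le1$ everywhere, with equality at every point that lies on a segment contained in $F$. Integrating against $\mu$, we see that
\begin{equation}\label{comp}
\nu\ge0,\quad\Gamma*\nu\ge1\text{ on }F\quad\Longrightarrow\quad\capa F\le\nu(\RR^2).
\end{equation}
Fubini's theorem gives, for positive measures $\nu$ on $\overline B_3$,
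\begin{equation}\label{riesz}
\int_{B_2}\Big(\int\frac{d\nu(y)}{|x-y|}\Big)^2dx\le C\int\Gamma*\nu\,d\nu.
\end{equation}
Finally, define the relative capacity
\[
c(x,r)=\capa\big(r^{-1}(K-x)\cap\overline B_2\big)=\frac1{\log\big(16r/\gamma(K\cap\overline{B_{2r}(x)})\big)}.
\]
If $g\in\mathring W^{1,2}(\Omega)$ has mean $\bar g$ over $B_{2r}(x)$, then
\begin{equation}\label{poin}
c(x,r)\,|\bar g|^2\le C\int_{B_{2r}(x)}|\nabla g|^2dy.
\end{equation}
This well-known inequality follows, for $g\in C_0^\infty(\Omega)$, $x=0$ and $r=1$, by integrating the bound $|g(y)-\bar g|\le C\int_{B_2}|\nabla g(z)||y-z|^{-1}dz$ against the equilibrium measure and using \eqref{riesz}.

\begin{proposition}\label{flat}
There are absolute constants $\eps,\Lambda>0$ with the following property. Let $K\subset\RR^2$ be closed, $c(x,r)<\kappa\le\eps$, and $\Psi\in C^2_0(B_r(x))$. Then there is $e\in W^{2,2}(\RR^2)$, with compact support in $B_{2r}(x)$, such that $\Psi+e$ is flat and
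\begin{equation}\label{cost}
\|\nabla^2e\|_2^2\le\Lambda\kappa\,r^2\|\nabla^2\Psi\|_\infty^2.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step I, the induction.} By continuity of capacity, we may replace $K$ by its closed $\delta$-neighborhood for a small $\delta>0$. So assume that $K$ is a union of closed discs of radius $\delta$. For such $K$ we prove \eqref{cost} with $\kappa=c(x,r)$, whenever $c(x,r)\le\eps$.

Suppose first that $r\le\delta$. If $K$ met $\overline{B_r(x)}$, then $K\cap\overline{B_{2r}(x)}$ would contain a segment of length $r$, and $c(x,r)\ge1/\log64>\eps$. Hence $e=0$ will do. By induction it now suffices to treat a given disc, assuming the assertion for all discs of at most half its radius.

Normalize so that $x=0$, $r=1$, $\|\nabla^2\Psi\|_\infty=1$, and put $m=c(0,1)\le\eps$. If $m=0$, then $K\cap B_2$ is empty, so let $m>0$. The constants $C$ below do not depend on $\eps$, $\Lambda$ or $\delta$.

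\medskip\noindent{\bf Step II, a Whitney covering.} Let $\mu$ be the equilibrium measure of $K\cap\overline B_2$, and put
\[
v=\Gamma*\mu,\qquad G=\{v>1/2\}.
\]
The set $G$ is open and contains $K\cap B_2$. For small $\eps$ it lies in $B_3$. By \eqref{comp} it contains no disc of radius larger than $16e^{-1/(2m)}$.

Cover $G$ by Whitney discs $B^j=B_{r_j}(x_j)$, $r_j=\operatorname{dist}(x_j,\partial G)/20$, such that the discs $10B^j$ have bounded overlap. Choose a partition of unity $\chi_j\in C_0^\infty(B^j)$ on $G$ with $|\nabla^i\chi_j|\le Cr_j^{-i}$, $i\le2$. We have $r_j\le e^{-1/(2m)}$. If $2B^i$ meets $2B^j$, then $r_i\approx r_j$ and $2B^j\subset8B^i$. Let $J$ be the finite set of those $j$ for which $B^j$ meets $K\cap\overline B_{3/2}$, and put $c_j=c(x_j,r_j)$. We claim that
\begin{equation}\label{sumc}
\sum_{j\in J}c_j\le Cm.
\end{equation}

Take $j\in J$, $x\in K\cap\overline{2B^j}$, and $y\in\partial G$ with $|y-x_j|=20r_j$. For $z\notin4B^j$ we have $\Gamma(x-z)\le\Gamma(y-z)+C$. For $z\in4B^j$ we have $\Gamma(x-z)\le\Gamma((x-z)/r_j)+\Gamma(y-z)+C$. Since $v(x)=1$ and $v(y)\le1/2$,
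\[
\int_{4B^j}\Gamma\Big(\frac{x-z}{r_j}\Big)\,d\mu(z)\ge\frac12-Cm\ge\frac13.
\]
By \eqref{comp}, $c_j\le3\mu(4B^j)$, and \eqref{sumc} follows.

\medskip\noindent{\bf Step III, reducing the gradient on $G$.} The superharmonic function $\tilde v=\min(v,1/2)$ equals $v$ outside $B_3$. Hence $\tilde v=\Gamma*\tilde\mu$ for a positive measure $\tilde\mu$ of mass $m$ supported in $\overline B_3\setminus G$. Let $\Gamma_0$ be the product of $\Gamma$ and a function in $C_0^\infty(B_{1/8})$ that equals $1$ near the origin. Define
\[
\Psi_1(x)=\Psi(x)-2\int\big(\Psi(x)-\Psi(y)\big)\Gamma_0(x-y)\,d\tilde\mu(y).
\]
This function is supported in $\overline B_{9/8}$. Differentiating, we find that $|\nabla^2(\Psi_1-\Psi)(x)|\le C\int|x-y|^{-1}d\tilde\mu(y)$. By \eqref{riesz},
\begin{equation}\label{e1}
\|\nabla^2(\Psi_1-\Psi)\|_2^2\le Cm.
\end{equation}
Moreover, $\Gamma_0*\tilde\mu=\tilde v+O(m)$ on $B_2$, so
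\[
\nabla\Psi_1=(1-2\tilde v)\nabla\Psi+O(m),\qquad
\nabla^2\Psi_1(x)=(1-2\tilde v)\nabla^2\Psi+O\Big(\int\frac{d\tilde\mu(y)}{|x-y|}\Big).
\]
On $10B^j$ we have $\tilde v=1/2$, and the support of $\tilde\mu$ is at distance at least $10r_j$. Therefore $\Psi_1\in C^2(G)$ and
\begin{equation}\label{small1}
|\nabla\Psi_1|+r_j|\nabla^2\Psi_1|\le Cm\quad\text{on }10B^j.
\end{equation}
If $L\ge1$, $x\in LB^j$ and $y\in\operatorname{supp}\tilde\mu$, then $|x-y|\le(1+L)|x_j-y|$. Thus $\tilde v(x)\ge1/2-m\log(1+L)$, and
\begin{equation}\label{small2}
|\nabla\Psi_1|\le Cm\log(1+L)\quad\text{on }LB^j.
\end{equation}

\medskip\noindent{\bf Step IV, the heavy discs.} Call $j\in J$ {\it heavy} if $c_j>\eps$, and {\it light} otherwise. By \eqref{sumc}, at most $C$ indices are heavy. Start with the discs $8B^j$, $j$ heavy. Whenever the doubles of two discs meet, replace the pair by the fivefold dilate of the larger one. This process ends with at most $C$ discs $D_i$ that have disjoint doubles and cover all the heavy $8B^j$. Each $D_i$ has the form $LB^j$ with $L\le C$.

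For small $\eps$, all the $B^j$ and $D_i$ have radii below $1/100$ and areas below $m$. Let $y_i$ be the center of $D_i$, let $\zeta_i\in C_0^\infty(2D_i)$ be a standard cutoff equal to $1$ on $D_i$, and put
\[
\Psi_2=\Psi_1-\sum_i\zeta_i\,\big(\Psi_1-\Psi_1(y_i)\big).
\]
Then $\Psi_2$ is supported in $\overline B_{5/4}$ and is constant on $8B^j$ for every heavy $j$. By \eqref{e1} and \eqref{small2},
\begin{equation}\label{e2}
\|\nabla^2(\Psi_2-\Psi)\|_2^2\le Cm.
\end{equation}
If $10B^j$ meets $2D_i$, then $r_j$ is at most $C$ times the radius of $D_i$, because a fixed dilate of $D_i$ meets $\partial G$. Hence \eqref{small1} and \eqref{small2} give
\begin{equation}\label{small3}
|\nabla\Psi_2|+r_j|\nabla^2\Psi_2|\le Cm\quad\text{on }10B^j,\quad j\in J.
\end{equation}

\medskip\noindent{\bf Step V, the light discs.} For light $j$ put $a_j=\Psi_2(x_j)$. The induction hypothesis and \eqref{small3} provide $e_j$ and $e_j'$, compactly supported in $2B^j$, such that $\chi_j+e_j$ and $\chi_j(\Psi_2-a_j)+e_j'$ are flat, and
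\[
\tn{e_j}_{2B^j}\le C\sqrt{\Lambda c_j},\qquad\tn{e_j'}_{2B^j}\le Cmr_j\sqrt{\Lambda c_j}.
\]
If $\Psi_2$ is constant on $B^j$, we take $e_j'=0$. All sums in this step are over light $j$. Set
\[
E=\sum e_j,\qquad s_j=(a_j-\Psi_2)e_j+e_j',\qquad\widetilde\Psi=\Psi_2+\frac{\sum s_j}{1+E}.
\]
If $\Lambda\eps$ is small, then $|E|\le1/2$ and $\tn E_{2B^j}\le1$. By \eqref{small3}, $\tn{s_j/(1+E)}_{2B^j}\le Cmr_j\sqrt{\Lambda c_j}$. Bounded overlap and \eqref{sumc} now give
\[
\|\nabla^2(\widetilde\Psi-\Psi_2)\|_2^2\le C\Lambda m^2\sum c_j\le C\Lambda m^3.
\]
Together with \eqref{e2}, this shows that $e=\widetilde\Psi-\Psi$ satisfies $\|\nabla^2e\|_2^2\le C_1m+C_1\Lambda\eps^2m$. We choose $\Lambda=2C_1$ and then take $\eps$ small, which gives \eqref{cost}. The support of $e$ is a compact subset of $B_2$.

It remains to check that $\widetilde\Psi$ is constant near each $x\in K$. Note that $s_j=0$ whenever $\Psi_2$ is constant on $2B^j$. Suppose that $|x|>3/2$, or that $x\in\overline{B^i}$ for a heavy $i$. Then $\Psi_2$ is constant near $x$ and on every $2B^j$ that meets a small neighborhood of $x$, so $\widetilde\Psi=\Psi_2$ is constant near $x$. In the remaining case $\sum\chi_j=1$ near $x$, and there
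\[
\widetilde\Psi=\frac{\sum\big[a_j(\chi_j+e_j)+\chi_j(\Psi_2-a_j)+e_j'\big]}{\sum(\chi_j+e_j)}.
\]
This is a quotient of flat functions.
\end{proof}

\section{Integral identity and global estimate: logarithmic weight}\label{s3}

In this section the origin is an arbitrary point of the plane, $u=\nabla^\perp\psi$ satisfies \eqref{weak}, and $c(s)=c(0,s)$. For functions $\psi,\Theta$ we write $\langle\psi,\Theta\rangle=\int\nabla^2\psi:\nabla^2\Theta\,dx$. Put
\[
\E(s)=\int_{B_s}|\nabla u|^2dx,\qquad\mathcal A(s)=\E(2s)-\E(s/2).
\]

Fix a radial $\zeta\in C_0^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Fix a smooth $\beta:\RR\to[0,1]$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. Let $\chi=\beta\circ\zeta$ and $\chi_s(x)=\chi(x/s)$. The weight behind the estimates below is
\[
w(x)=\int_\rho^R\chi_s(x)\,\frac{ds}s,
\]
which equals $\log|x|^{-1}$ plus a constant for $\rho<|x|<R/2$. We work with one value of $s$ at a time and integrate at the end.

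Regard $\chi$ as a function of $r=|x|$ and put $\varrho(r)=-\frac12(r^2\chi''+3r\chi')$. Then $\varrho$ is supported in $[1/2,1]$ and $\int\varrho\,dr/r=1$. Let $U(r)$ be the mean of $\nabla\psi$ over the circle $|x|=r$, and define
\[
W(s)=\int_0^\infty\varrho(r/s)\,U(r)\,\frac{dr}r .
\]
Thus $W(s)$ is a smooth average of $\nabla\psi$ over an annulus. Poincar\'e's inequality and \eqref{poin} give
\begin{equation}\label{W}
s^{-2}\int_{B_{2s}}|\nabla\psi-W(s)|^2dx\le C\E(2s),\qquad c(s)\,|W(s)|^2\le C\E(2s).
\end{equation}

\begin{lemma}\label{ident}
For every $\xi\in\RR^2$ and $s>0$,
\[
\langle\psi,\chi_s\,\xi\cdot x\rangle=-4\pi\,sW'(s)\cdot\xi .
\]
\end{lemma}

\begin{proof}
We may assume that $\psi$ is smooth. The left side equals $\int\Delta\psi\,\Delta(\chi_s\,\xi\cdot x)\,dx$, and $\Delta(\chi_s\,\xi\cdot x)=-2r^{-2}\varrho(r/s)\,\xi\cdot x$. Also
\[
\int_{|x|=r}\Delta\psi\,\frac x{|x|}\,d\sigma=\int_{B_r}\Delta\nabla\psi\,dx=2\pi rU'(r).
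\]
So the left side is $-4\pi\int\varrho(r/s)U'(r)\cdot\xi\,dr$. This integral is $sW'(s)\cdot\xi$.
\end{proof}

From now on $\eps$ is the constant of Proposition~\ref{flat}, decreased if necessary by an absolute factor.

\begin{theorem}\label{global}
Suppose that $c(s)<\eps$ for all $0<s<R$, and put $F(s)=s^{2-2/q}\|f\|_{L^q(B_{2R})}$. Then
\begin{equation}\label{glob}
\sup_{0<s\le R}|W(s)|^2+\int_0^R\E(2s)\,\frac{ds}s\le C\big(|W(R)|^2+\E(2R)+F(R)^2\big),
\end{equation}
and for $0<s<R$
\begin{equation}\label{lin}
s|W'(s)|\le C\sqrt{c(s)\E(2s)}+CF(s).
\end{equation}
\end{theorem}

\begin{proof}
{\bf Step I, the corrected weight.} Fix $s<R$ and $\kappa\in(c(s),\eps)$. Apply Proposition~\ref{flat} to $\zeta(\cdot/s)$. The correction $e$ satisfies $\|e\|_\infty\le C\sqrt\kappa\le1/4$. Hence
\[
\tilde\chi=\beta\big(\zeta(\cdot/s)+e\big)
\]
is flat, equals $1$ on $B_{s/2}$, and vanishes outside $B_s$. The difference $\tilde\chi-\chi_s$ is therefore supported in the annulus $s/2\le|x|\le s$, and $\tn{\tilde\chi-\chi_s}_{B_{2s}}\le C\sqrt\kappa$.

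Let $a$ be the mean of $\psi$ over $B_{2s}$ and put $\psi^*=\psi-a-W(s)\cdot x$. We abbreviate $\E=\E(2s)$, $\mathcal A=\mathcal A(s)$, $W=W(s)$. By \eqref{W},
\[
\tn{\psi^*}_{B_{2s}}\le Cs\sqrt\E,\qquad\tn{\psi-a}_{B_{2s}}\le Cs\big(|W|+\sqrt\E\big).
\]

\medskip\noindent{\bf Step II, one scale.} By \eqref{adm}, we may test \eqref{weak} with $\nabla^\perp\Theta$, where
\[
\Theta=\tilde\chi\,(\psi-a)=\chi_s\,W\cdot x+\chi_s\psi^*+(\tilde\chi-\chi_s)(\psi-a).
\]
By Lemma~\ref{ident}, the first term contributes $-2\pi s\frac d{ds}|W|^2$ to $\langle\psi,\Theta\rangle$. Since $\nabla\chi_s$ is supported in the annulus,
\[
\langle\psi,\chi_s\psi^*\rangle\ge\E(s/2)-C\sqrt{\mathcal A\E}=\E-\mathcal A-C\sqrt{\mathcal A\E}.
\]
The third term is also supported in the annulus, so
\[
|\langle\psi,(\tilde\chi-\chi_s)(\psi-a)\rangle|\le C\sqrt{\mathcal A}\,\sqrt\kappa\,\big(|W|+\sqrt\E\big).
\]
The H\"older and Sobolev inequalities give
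\[
\Big|\int f\cdot\nabla^\perp\Theta\,dx\Big|\le CF(s)\|\nabla^2\Theta\|_2\le CF(s)\big(|W|+\sqrt\E\big).
\]
Combine these bounds and let $\kappa\downarrow c(s)$. By \eqref{W}, $\sqrt{c(s)}\,|W|\le C\sqrt\E$. After Young's inequality we obtain
\begin{equation}\label{ode}
-2\pi s\frac d{ds}|W(s)|^2+\frac12\E(2s)\le C\mathcal A(s)+CF(s)^2+CF(s)|W(s)|.
\end{equation}

\medskip\noindent{\bf Step III, integration.} Fubini's theorem gives $\int_0^R\mathcal A(s)\,ds/s\le C\E(2R)$. Integrating \eqref{ode} over $(\rho,R)$ against $ds/s$, we get
\[
|W(\rho)|^2+\int_\rho^R\E(2s)\frac{ds}s\le C\Big(|W(R)|^2+\E(2R)+F(R)^2+F(R)\sup_{[\rho,R]}|W|\Big).
\]
Take the supremum over $\rho\in[\rho_0,R]$, absorb the last term, and let $\rho_0\to0$. This proves \eqref{glob}.

For \eqref{lin}, let $|\xi|=1$ and apply Proposition~\ref{flat} to $\Psi=\chi_s\,\xi\cdot x$. Then $\|\nabla^2e\|_2\le C\sqrt\kappa$. Testing \eqref{weak} with $\nabla^\perp(\Psi+e)$ and using Lemma~\ref{ident} gives
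\[
4\pi|sW'(s)\cdot\xi|\le|\langle\psi,e\rangle|+CF(s)\le C\sqrt{\kappa\,\E(2s)}+CF(s).
\]
It remains to let $\kappa\downarrow c(s)$.
\end{proof}

\section{Pointwise estimates for solutions to the Stokes system}\label{s4}

\begin{proof}[Proof of Theorem~\ref{t1}]
By interior regularity, $u$ is continuous in $\Omega$. Take $x$ as the origin. Then $|u(x)|=\lim_{s\to0}|W(s)|$, and $c(s)=0$ for small $s$.

If $c(s)<\eps$ for all $s\le r/2$, put $R=r/2$. In this case $|W(R)|\le Cr^{-1}\|u\|_{L^2(B_r)}$.

Otherwise let $R>0$ be the infimum of those $s\le r/2$ with $c(s)\ge\eps$. Choose one such $s$ in $[R,2R]$. Both inequalities in \eqref{W}, applied at this $s$, give
\[
|W(R)|^2\le2|W(s)|^2+C\E(2s)\le C\E(r).
\]

In either case Theorem~\ref{global} applies, and \eqref{glob} yields \eqref{local}.

For \eqref{xie}, let $u\ne0$, so that $Au\ne0$. Use \eqref{local} with $q=2$, $f=Au$ and $r^2=\|u\|_2/\|Au\|_2$, together with $\|\nabla u\|_2^2\le\|u\|_2\|Au\|_2$.
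\end{proof}

\begin{corollary}\label{cor}
In every open set $\Omega\subset\RR^2$,
\[
\|e^{-tA}f\|_\infty\le Ct^{-1/2}\|f\|_2,\qquad f\in H,\quad t>0.
\]
If $|\Omega|<\infty$ and $1<q\le2$, the solution of \eqref{weak} satisfies
\begin{equation}\label{Lq}
\|u\|_\infty\le C_q|\Omega|^{1-1/q}\|f\|_q.
\end{equation}
\end{corollary}

\begin{proof}
The first bound follows from \eqref{xie} and the spectral theorem. For the second, Sobolev's inequality gives $\|\nabla u\|_2\le C|\Omega|^{1-1/q}\|f\|_q$ and $\|u\|_2\le C|\Omega|^{1/2}\|\nabla u\|_2$. Now apply \eqref{local} with $r=|\Omega|^{1/2}$.
\end{proof}

If $u\in V$, then $(u\cdot\nabla)u\in L^q$ for all $1<q<2$. Hence, for $f\in L^q$ with such $q$, every solution $u\in V$ of the stationary Navier--Stokes equations is bounded as well.

\section{The Wiener test}\label{s5}

\begin{proof}[Proof of Theorem~\ref{t2}]
Take $O$ as the origin and $q=2$. Condition \eqref{wiener} says that $\int_0^1c(s)\,ds/s=\infty$.

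\medskip\noindent{\bf Step I, sufficiency.} Assume \eqref{wiener} and let $f\in L^2(\Omega)$. We claim that $\liminf_{s\to0}|W(s)|=0$.

If $c(s)\ge\eps$ along a sequence $s\to0$, this follows from \eqref{W}, because $\E(2s)\to0$. Otherwise Theorem~\ref{global} applies with some $R>0$. Then \eqref{W} and \eqref{glob} give
\[
\int_0^Rc(s)|W(s)|^2\,\frac{ds}s\le C\int_0^R\E(2s)\,\frac{ds}s<\infty,
\]
and the claim follows from \eqref{wiener}.

Now apply \eqref{local} in the discs $B_s(x)$, $x\in B_s\cap\Omega$. By \eqref{W},
\[
\sup_{B_s\cap\Omega}|u|\le C\big(|W(s)|+\sqrt{\E(2s)}+s\|f\|_2\big).
\]
The left side is monotone in $s$ and the right side has lower limit $0$. So $u(x)\to0$ as $x\to O$.

\medskip\noindent{\bf Step II, necessity.} Assume that $\int_0^1c(s)\,ds/s<\infty$. The definition of $c$ shows that $c(s')\ge c(s)/2$ for $s\le s'\le2s$. Hence $c(s)\to0$, and
\[
\delta^2:=R+c(R)+\int_0^Rc(s)\,\frac{ds}s\longrightarrow0\quad\text{as }R\to0.
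\]
Fix a unit vector $\xi$ and a small $R$. Put $v_0=\nabla^\perp(\chi_R\,\xi\cdot x)$. Let $u$ be the orthogonal projection of $v_0$ onto $V$ with respect to the norm $\|g\|_*^2=\|\nabla g\|_2^2+R^{-2}\|g\|_2^2$. Proposition~\ref{flat} with $\kappa=\delta^2$ shows that $\|u-v_0\|_*\le C\delta$.

The field $u$ satisfies \eqref{weak} with
\[
f=-\Delta v_0+R^{-2}(v_0-u)\in L^2(\Omega).
\]
Since $v_0$ is constant on $B_{R/2}$,
\[
|W(R/4)-\xi|+\sqrt{\E(R/2)}+R\|f\|_{L^2(B_{R/2})}\le C\delta.
\]
Apply Theorem~\ref{global} with $R/4$ in place of $R$. By \eqref{glob}, $\int_0^{R/4}\E(2s)\,ds/s\le C$. Then \eqref{lin} and the Cauchy--Schwarz inequality give $\int_0^{R/4}|W'(s)|\,ds\le C\delta$.

For small $R$ it follows that $|W(s)|\ge1/2$ for all $s<R/4$. By \eqref{Lq}, the bound $|W(s)|\ge1/4$ persists when $f$ is replaced by an element of $C_0^\infty(\Omega)$ close enough to it in $L^2$. The corresponding solution does not tend to $0$ at $O$.
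\end{proof}

\section{Estimates for the resolvent and for nonstationary problems}\label{s6}

As in \cite{AG,AGH}, we control the harmonic part of the equation by the maximum of the solution and then absorb it. In the plane this can be done for the conjugate of the pressure, with no regularity of the boundary.

\begin{proof}[Proof of Theorem~\ref{t3}]
Suppose first that $\Omega$ is bounded and $K$ has finitely many components $K_0,\dots,K_N$. Constants may depend on $N$ and $\theta$. We shall find $R=R(N,\theta)$ such that \eqref{res} holds, with $C=C(N,\theta)$, whenever
\begin{equation}\label{sep}
|\lambda|^{1/2}\operatorname{dist}(K_i,K_j)>2R+8\quad\text{for all }i\ne j.
\end{equation}

By scaling, let $|\lambda|=1$ and $\|f\|_\infty=1$. Write $f=\nabla^\perp\psi_0$ and $u=(\lambda+A)^{-1}f=\nabla^\perp\psi$. The number $M=\|u\|_\infty$ is finite by Theorem~\ref{t1}, applied to real and imaginary parts. We may assume that $M\ge1$.

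The functions $\psi$ and $\psi_0$ are constant on each $K_j$. So $\phi=\lambda\psi-\psi_0$ equals a constant $b_j$ on $K_j$, and it is Lipschitz with constant $2M$. The equation reads
\begin{equation}\label{req}
\langle\psi,\Theta\rangle+\int\nabla\phi\cdot\nabla\Theta\,dx=0\qquad\text{whenever }\nabla^\perp\Theta\in V.
\end{equation}
Let $d(x)=\operatorname{dist}(x,K)$, and fix a radial $\omega\in C_0^\infty(B_1)$ with integral $1$.

\medskip\noindent{\bf Step I, the oscillation of $\phi$ is at most $CM$.} By \eqref{req}, $h=\phi-\Delta\psi$ is harmonic in $\Omega$, and $\int\nabla h\cdot\nabla\Theta\,dx=0$ whenever $\nabla\Theta\in C_0^\infty(\Omega)$. Where $d>1$ we have $h=\omega*h=\omega*\phi-\omega*\Delta\psi$. Therefore
\[
|h-\phi|\le C_0M\quad\text{on }\{d>1\}.
\]

Put $L=4C_0+4$. Suppose that $\operatorname{Re}\phi$ takes a value $t$ with $|t-\operatorname{Re}b_j|>2LM$ for all $j$. Then the set $S=\{|\operatorname{Re}\phi-t|<LM\}$ is relatively compact in $\{d>1\}$. Let $T$ be smooth, equal to $0$ below $t-LM/2$, equal to $1$ above $t+LM/2$, and with $T'>0$ in between. Define
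\[
\Theta=T(\operatorname{Re}h)\ \text{ on }S,\qquad\Theta=T(\operatorname{Re}\phi)\ \text{ off }S.
\]
Near $\partial S$ both formulas give the same value, $0$ or $1$. Hence $\Theta$ is smooth and $\nabla\Theta\in C_0^\infty(\Omega)$. It follows that $\int_ST'(\operatorname{Re}h)|\nabla\operatorname{Re}h|^2dx=0$, so $\Theta$ is constant on $\RR^2$. But $\Theta\in\{0,1\}$ on $K$, while $0<\Theta<1$ where $\operatorname{Re}\phi=t$. This is a contradiction.

The range of $\operatorname{Re}\phi$ is thus an interval covered by $N+1$ intervals of length $4LM$. The same argument applies to $\operatorname{Im}\phi$.

\medskip\noindent{\bf Step II, the local energy.} Take any point of $\Omega$ as the origin and let $R\ge4$. By \eqref{sep}, $B_{R+4}$ meets at most one $K_j$. Subtract constants from $\psi$ and $\psi_0$ so that both vanish on that component, or on $K_0$ if there is none. By Step~I, $|\phi|\le CM$.

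Let $\tau=\min(1,(d-2)_+)$ and $\psi_1=\omega*(\tau\psi_0)$. Then $\psi_1$ vanishes near $K$, and
\[
|\psi_1-\psi_0|+|\nabla\psi_1|+|\nabla^2\psi_1|\le C\quad\text{on }B_R.
\]
So $g=\lambda\psi-\psi_1$ satisfies $|g|+|\nabla g|\le CM$ on $B_R$. Equation \eqref{req} becomes
\[
\lambda^{-1}\langle g,\Theta\rangle+\int\nabla g\cdot\nabla\Theta\,dx=-\lambda^{-1}\langle\psi_1,\Theta\rangle+\int\nabla(\psi_0-\psi_1)\cdot\nabla\Theta\,dx.
\]

Choose $\eta\in C_0^\infty(B_R)$ with $0\le\eta\le1$, $\eta=1$ on $B_1$, and $|\nabla^i\eta|\le C|x|^{-i}/\log R$ for $i=1,2$. The function $\sigma=|\nabla\eta|+|\nabla^2\eta|$ satisfies $\|\sigma\|_2^2\le C/\log R$. We may take $\Theta=\eta^4\bar g$, because $\psi$ is a limit in $W^{2,2}(B_R)$ of smooth functions vanishing near $K\cap\overline B_R$. For $i=1,2$ we have $\nabla^i\Theta=\eta^4\nabla^i\bar g+O(M\eta^2\sigma)$. Put
\[
X^2=\int\eta^4\big(|\nabla^2g|^2+|\nabla g|^2\big)\,dx.
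\]
Since $|\arg\lambda|\le\theta$, we have $y+z\le C|\lambda^{-1}y+z|$ for $y,z\ge0$. Therefore
\[
X^2\le CXM\|\sigma\|_2+CR\big(X+M\|\sigma\|_2\big),\qquad\text{and so}\qquad X^2\le\frac{CM^2}{\log R}+CR^2.
\]

\medskip\noindent{\bf Step III, conclusion.} Apply \eqref{local} with $r=1$, $q=2$ and right-hand side $f-\lambda u$. This gives $|u(0)|^2\le C(X^2+1)$. The origin was an arbitrary point of $\Omega$, so
\[
M^2\le CM^2/\log R+CR^2,
\]
with $C$ independent of $R$. Fixing $R$ large gives $M\le C$.

If $\Omega$ is bounded and simply connected, then $N=0$ and \eqref{sep} is void. An unbounded simply connected domain is an increasing union of bounded simply connected domains $\Omega_n$. The union of the spaces $V(\Omega_n)$ is dense in $V$, so the corresponding solutions converge to $u$ in $W^{1,2}$, and \eqref{res} passes to the limit.

If $N\ge1$, condition \eqref{sep} holds for $|\lambda|\ge\lambda_0(\theta,\Omega)$. For smaller $|\lambda|$, we have $\|Au\|_2\le C\|f\|_2$, and \eqref{Lq} gives $|\lambda|\|u\|_\infty\le C\lambda_0|\Omega|\,\|f\|_\infty$.
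\end{proof}

By the usual contour integral, \eqref{res} implies that in every simply connected domain, with an absolute constant,
\[
\|e^{-tA}f\|_\infty+t\|Ae^{-tA}f\|_\infty\le C\|f\|_\infty,\qquad f\in\mathcal V,\quad t>0.
\]

We end with the application to the Navier--Stokes equations that motivates inequalities such as \eqref{xie}.

\begin{corollary}
Let $\Omega\subset\RR^2$ be any bounded open set and $u_0\in V$. The Leray solution of the Navier--Stokes equations with unit viscosity, no external force and initial value $u_0$ satisfies
\[
\sup_{t>0}\|\nabla u(t)\|_2^2+\int_0^\infty\|Au\|_2^2\,dt\le2\|\nabla u_0\|_2^2\,e^{C\|u_0\|_2^4},
\]
where $C$ is absolute. In particular, $u\in L^4(0,\infty;L^\infty(\Omega))$.
\end{corollary}

\begin{proof}
Use Galerkin approximations in eigenfunctions of $A$. They satisfy $\|u(t)\|_2\le\|u_0\|_2$ and $2\int_0^\infty\|\nabla u\|_2^2\,dt\le\|u_0\|_2^2$. Testing with $Au$ and using \eqref{xie},
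\[
\frac d{dt}\|\nabla u\|_2^2+2\|Au\|_2^2\le2\|u\|_\infty\|\nabla u\|_2\|Au\|_2\le\|Au\|_2^2+C\|u\|_2^2\|\nabla u\|_2^4.
\]
Gronwall's inequality gives the bound for the approximations. It passes to the limit, which is the unique Leray solution \cite{So}. The last assertion follows from \eqref{xie}.
\end{proof}

\end{document}
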